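\documentclass[10pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\gs}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{Nm}
\title{Signs of Metaplectic Theta Coefficients and Class Numbers}
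\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\tau(\pi)$ be the Fourier coefficient at a prime $\pi$ of Kubota's quartic theta function. Patterson's conjecture, proved by Hoffstein over $\Fq(t)$, expresses $\tau(\pi)^2$ as a Gauss sum and leaves the sign of $\tau(\pi)$ open. We determine this sign over $\Fq(t)$, $q\equiv1\pmod 8$, for primes of every degree. It is the Jacobi symbol $(2/h)$, where $h$ is the class number of $\Fq[t,\sqrt\pi]$, corrected in even degree by the norm of the fundamental unit. We also evaluate the sextic theta function at squarefree indices of odd degree, where the sign is $(h/3)$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Over a global field containing the $n$th roots of unity, Kubota \cite{Ku} constructed a theta function on the $n$-fold cover of $\mathrm{GL}_2$. Its Fourier coefficients measure the bias of the Gauss sums $\gs(m,c)$ of order $n$. Up to normalization, $\tau(m)$ is the residue of
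\[
\sum_c\gs(m,c)\,|c|^{-s}
\]
at $s=1+1/n$. The case $n=2$ is the theta function of Jacobi, and Patterson \cite{P1} showed that the coefficients for $n=3$ are again Gauss sums. For $n\ge4$ the Whittaker model is not unique, and the Hecke relations do not determine $\tau(\pi)$ at a prime $\pi$ \cite{KP}.

When $n=4$, Patterson conjectured that, apart from factors at the bad places,
\begin{equation}\label{patterson}
\tau(\pi)^2=2\,\overline{\gs(1,\pi)}\,|\pi|^{-1/2}.
\end{equation}
Eckhardt and Patterson \cite{EP} refined and tested this conjecture. See \cite{Su,FG} for partial results and \cite{FDH} for a recent account. For $n=6$, Br\"oker and Hoffstein \cite{BH} have conjectured a value of $\tau(\pi)^2$, while the conjecture of \cite{CFH} concerns square indices. All of these statements leave the sign of $\tau(\pi)$ undetermined. The situation resembles that of the quadratic Gauss sum, whose square is much easier to find than its value.

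\subsection{Geometric Theta Functions}
Over $\Fq(t)$, Hoffstein \cite{Ho} proved Patterson's conjecture. His work and that of Patterson \cite{P2,P3} express every coefficient as a finite sum of Gauss sums. The number of terms grows exponentially with the degree of the index, and to our knowledge no rule for the sign has been proposed, even in this setting.

The problem has a geometric side. Lysenko \cite{Ly} constructed the theta sheaves on the moduli stack of $\SL_2$-bundles on $\mathbb P^1$. Metaplectic Whittaker coefficients are tied to quantum groups by work of Gaitsgory \cite{Ga}, Sawin \cite{Sa} and Sawin--Whitehead \cite{SW}. In topology, the Jones polynomial at $i$ and at $e^{\pi i/3}$ is known to reduce to classical invariants of the double branched cover \cite{Mu,GJ}. We will show that the arithmetic counterpart of this reduction decides the sign. The role of the determinant of a knot is played by a class number.

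\subsection{Results}
Throughout, $n\in\{4,6\}$ and $q\equiv1\pmod{2n}$ is a power of the prime $p$. Fix a character $\eta$ of $\Fq^\times$ of order $2n$ and a nontrivial additive character $\psi$, and put
\[
\chi=\eta^2,\qquad G_i=\sum_{x\in\Fq^\times}\chi^i(x)\psi(x),\qquad \alpha=G_{n/2}/G_{n/2-1}.
\]
For monic $c\in\Fq[t]$, let $(a/c)=\chi\big(\prod_{c(z)=0}a(z)\big)$ and
\[
\gs(m,c)=\sum_{a\bmod c}(a/c)\,\psi(\mathrm{res}(ma/c)),
\]
where $\mathrm{res}$ is the coefficient of $t^{-1}$ at infinity. Let $C(m,j)$ be the sum of $\gs(m,c)$ over monic $c$ of degree $j$. Define
\begin{gather*}
A(m,j)=\sum_{l\ge0}q^{nl}C(m,j-nl),\\
\tau(m,j)=q^{-j-(n+1)l}A(m,j+nl)\qquad(l\gg0).
\end{gather*}
The last expression is independent of large $l$. It is the residue of Kubota's series, restricted to $\deg c\equiv j\pmod n$; up to normalization it is the coefficient $\rho_0(m,\eps,j)$ of \cite{P3}.

For $m$ monic and squarefree of degree $d$, let $\Delta=4^{d-1}\disc(m)$, and let $h$ be the class number of the ring $\Fq[t,\sqrt m]$. Our main theorem is the following.

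\begin{theorem}\label{quartic}
Let $n=4$, and let $\pi$ be a monic irreducible polynomial.
\begin{enumerate}
\item If $\deg\pi=2g+1$, then
\[
\tau(\pi,g)=\alpha^g\,\eta(\Delta)\leg2h.
\]
\item If $\deg\pi=2k$, let $u_1+u_2\sqrt\pi$ be a fundamental unit with $u_1$ monic, and let $b=u_1^2-\pi u_2^2\in\Fq^\times$ be its norm. Then
\[
\tau(\pi,k)+\alpha\,\tau(\pi,k-1)=\alpha^k\,\eta(\Delta)\leg2h\big(\eta(b)+\bar\eta(b)\big).
\]
\end{enumerate}
\end{theorem}

In part (2) the last factor is $\pm\sqrt2$, which accounts for the $2$ in (\ref{patterson}). The two parts are proved in sections \ref{sec:odd} and \ref{sec:even}.

\begin{theorem}\label{sextic}
Let $n=6$, and let $m$ be monic and squarefree of degree $2g+1\ge3$. If $3\nmid h$, then
\[
\tau(m,g)+\alpha\,\tau(m,g-1)=(-\alpha)^g\,\chi^2(\Delta)\leg h3.
\]
For any $h$, the squared absolute value of the left side is the order of the $3$-torsion in the class group.
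\end{theorem}

These formulas determine the coefficients for all $j$. A change of variables gives
\[
\tau\big(\lambda^dm(t/\lambda),j\big)=\chi(\lambda)^{j(j-1-d)}\,\tau(m,j)\qquad(\lambda\in\Fq^\times).
\]
Taking $\lambda$ to be a nonsquare separates the two terms on the left in either theorem. The other values of $j$ follow from (\ref{hecke}) below.

We also evaluate the quartic coefficients at every squarefree index, as explicit multiples of the character of a finite group (theorem \ref{trace} and equation (\ref{eventrace})). The Hecke relations at finite primes \cite[\S2]{P3} reduce every index to this case, so the quartic theta function over $\Fq(t)$ is completely determined. We prove nothing about number fields, and we do not treat sextic indices of even degree.

Sections \ref{sec:gauss} and \ref{sec:sheaves} rederive results of Hoffstein, Patterson and Lysenko in the normalization we need. Section \ref{sec:monodromy} computes the geometric monodromy from known results on the Knizhnik--Zamolodchikov equation. This gives the formulas only up to an unknown constant in each degree, which would still conceal the sign. Section \ref{sec:special} finds the constants, and section \ref{sec:formula} passes to class numbers.

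\section{Gauss Sums and Determinant Lines}\label{sec:gauss}
In this section we write $\tau$ as a Fourier transform. Since $-1$ is an $n$th power in $\Fq$, signs in determinants do not affect $\chi$, and we do not track them.

\subsection{Determinant Lines}
Let $P_d=H^0(\mathbb P^1,\cO(d))$ be the space of polynomials of degree at most $d$, or of binary forms of degree $d$. Monomials give bases of $P_d$ and of $H^1(\cO(-d-2))=P_d^\vee$. For an $\SL_2$-bundle $V$ on $\mathbb P^1$, set
\[
\lambda(V)=\det R\Gamma(V(-1))^{-1}.
\]
A nowhere vanishing section $v$ of $V(N)$ will be said to have \emph{height} $N$. It gives an exact sequence $0\to\cO(-N)\to V\to\cO(N)\to0$, and hence a basis $\eps(v)$ of $\lambda(V)$. Multiplying $v$ by $\mu$ multiplies $\eps(v)$ by $\mu^{2N}$.

Let $c=\prod(y_iX-x_iY)$ be a binary form with divisor $D$, factored over $\bar{\mathbb F}_q$. Regard $a\in H^0(\cO_D(e))$ as a homogeneous function of degree $e$, and put $\Nm_c(a)=\prod a(x_i,y_i)$. If $c$ has degree $0$, this means $c^e$.

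\begin{lemma}\label{norm}
Let $v,w$ be non-proportional, of heights $N,N'$. Put $c=w\wedge v$, and write $v=aw$ on the divisor $D$ of $c$. Then $\eps(v)=\pm\Nm_c(a)\,\eps(w)$.
\end{lemma}
\begin{proof}
The quotient of $V$ by $v$ and $w$ is identified with $\cO_D(N')$ by $w\wedge$, and with $\cO_D(N)$ by $v\wedge$. The two identifications differ by $a$. By additivity of determinants, $\pm\eps(v)/\eps(w)$ is the determinant of
\[
a:H^0(\cO_D(N'-1))\to H^0(\cO_D(N-1)),
\]
computed in the bases given by the resolutions by $c$. This determinant and $\Nm_c(a)$ are invariant under $\SL_2(\bar{\mathbb F}_q)$, and homogeneous of degree $N-N'$ in $c$. So we may assume that $c$ is monic of full degree. Both bases are then $\pm1\wedge t\wedge\dots\wedge t^{\deg c-1}$, and the determinant is the norm of $a$.
\end{proof}

\subsection{Eisenstein Sums}
Let $V=\cO(r)\oplus\cO(-r)$ with $r\ge0$, and let $v_1$ be the inclusion of the first summand. Suppose that $n\mid2N$. For a line $L$ in the fibre $V_\infty$, define
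\[
E_N(L)=\sum_{l\ge0}q^{nl}\sum_v\chi\big(\eps(v)/\eps(v_1)\big).
\]
The inner sum runs over the $v$ of height $N-nl$ with $v(\infty)\in L$, modulo scalars.

\begin{lemma}\label{eis}
If $N\not\equiv r\pmod n$, then $E_N(L)=0$. If $N\equiv r\pmod n$ and $N\ge r$, then $E_N(L)=q^{N+r+(N-r)/n}$ for every $L$.
\end{lemma}
\begin{proof}
Write a section of height $N$ as $(a,c)\in P_{N+r}\times P_{N-r}$, and fix $c\ne0$. Then $a$ is equidistributed modulo $c$. By lemma \ref{norm}, the sum over $a$ vanishes unless the divisor of $c$ is $nB$ for some $B$. In that case it equals $q^{N+r+1}\prod_{z\in B}(1-q^{-\deg z})$, the product being over closed points. The case $c=0$ occurs only in height $-r$. This proves the first claim.

Now let $N=r+nl$. The generating series in $\deg B$ of the above products is $(1-u)/(1-qu)$ for $\infty\notin B$, and $(1-q^{-1})u/(1-qu)$ for $\infty\in B$. The sum over heights multiplies each series by $(1-u)^{-1}$. So the lines other than $L_1=\langle v_1(\infty)\rangle$ contribute $q^{N+r+1+l}$ in total. The line $L_1$ contributes $q^{N+r}(q^l-1)$, together with $q^{N+r}$ from $v_1$ itself. Finally, the unipotent automorphisms of $V$ fixing $v_1$ act trivially on $\lambda(V)$ and permute the $q$ lines other than $L_1$ transitively.
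\end{proof}

\subsection{Fourier Coefficients}
An element $x\in P_{2k}^\vee$ defines an extension
\[
0\to\cO(-k-1)\xrightarrow{\ v_0\ }V_x\to\cO(k+1)\to0.
\]
Write $V_x\cong\cO(r)\oplus\cO(-r)$. Then $r=r(x)\le k+1$, with equality only for $x=0$. For $r_0\in\{0,n/2\}$, define
\[
\theta_{r_0}(x)=\begin{cases}q^{(r-r_0)(1-1/n)}\,\chi\big(\eps(v_1)/\eps(v_0)\big)&r\equiv r_0\pmod n,\\0&\text{otherwise.}\end{cases}
\]
Where $r(x)=0$, the function $\theta_0$ is $\chi$ of the Hankel determinant of $x$.

\begin{proposition}\label{fourier}
For every $m\in P_{2k}$,
\begin{equation}\label{ft}
\tau(m,k+1+r_0)=q^{r_0-k}\sum_{x\in P_{2k}^\vee}\theta_{r_0}(x)\,\psi(\langle m,x\rangle).
\end{equation}
If $m$ is monic of degree $d$, and $d-2j\equiv e\pmod n$ with $0\le e<n$, then
\begin{equation}\label{hecke}
\tau(m,j+n)=q\,\tau(m,j),\qquad\tau(m,j+e+1)=G_{e+1}\,\tau(m,j).
\end{equation}
In particular, $\tau(m,j)=0$ when $e=n-1$.
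\end{proposition}
\begin{proof}
Let $n\mid 2N$ and $J=N+k+1$, and let $c\in P_J$ be nonzero, with divisor $D$. Consider the sequence
\[
0\to\cO(-2k-2)\xrightarrow{\ c\ }\cO(N-k-1)\to\cO_D(N-k-1)\to0.
\]
Pairs $(x,v)$ with $v$ of height $N$ in $V_x$ and $v_0\wedge v=c$ correspond to units $a\in H^0(\cO_D(N-k-1))$. Here $v=av_0$ on $D$, and $x$ is, up to sign, the image of $a$ under the connecting map. By lemma \ref{norm},
\begin{multline}\label{local}
\sum_{(x,v)}\chi\big(\eps(v)/\eps(v_0)\big)\psi(\langle m,x\rangle)\\
=\sum_a\chi(\Nm_ca)\,\psi\Big(\sum_{z\in D}\Res_z\frac{ma\,dt}c\Big).
\end{multline}
The condition $v(\infty)\notin\langle v_0(\infty)\rangle$ means that $c$ has degree $J$. For such monic $c$ the right side is $\gs(m,c)$. Summing, we find
\[
A(m,J)=\sum_x\psi(\langle m,x\rangle)\,\chi\big(\eps(v_1)/\eps(v_0)\big)\sum_{L\ne\langle v_0(\infty)\rangle}E_N(L).
\]
Lemma \ref{eis}, with $N=r_0+nl\ge k+1$, shows that $\tau$ is well defined and gives (\ref{ft}).

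The first relation in (\ref{hecke}) holds by definition. For the second, take $2k=d+e$ and a large $J\equiv j+e+1\pmod n$, so that $n\mid2N$. Now use the remaining line $L=\langle v_0(\infty)\rangle$. By lemma \ref{eis} it contributes $q^{-1}A(m,J)$. The term $v=v_0$ does not depend on $x$, so it drops out. In the other terms $c$ is a monic polynomial of degree $J-f$ with $f\ge1$, and (\ref{local}) is $\gs(m,c)$ times a Gauss sum at infinity. Since $m$ vanishes to order $e$ there, this Gauss sum is $q^eG_{e+1}$ if $f=e+1$ and zero otherwise. The same holds in the heights $N-nl$. Therefore $A(m,J)=q^{e+1}G_{e+1}A(m,J-e-1)$. The last assertion follows from $G_n=-1$.
\end{proof}

We record three further formulas:
\begin{equation}\label{easy}
\begin{gathered}
\tau(um,j)=\bar\chi(u)^j\,\tau(m,j)\quad(u\in\Fq^\times),\qquad\tau(m,0)=1\quad(m\in P_{n-2}),\\
\tau(0,j)=q^{j/n}\ \text{ if }n\mid j,\qquad\tau(0,j)=0\ \text{ otherwise}.
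\end{gathered}
\end{equation}
The second is (\ref{ft}) with $k+1=r_0=n/2$. The others follow directly from the definitions.

\section{Theta Sheaves}\label{sec:sheaves}
Fix $\ell\ne p$ and an isomorphism $\bar{\mathbb Q}_\ell\cong\C$. Trace functions are considered over all finite extensions of $\Fq$, with characters composed with the norm or trace. By the Hasse--Davenport theorem, $-G_i$ behaves as a Frobenius eigenvalue. We write $a\cV$ for the twist of $\cV$ that multiplies Frobenius by $a$, and $\cL_\chi(f)$ for a Kummer sheaf. Intersection complexes are placed so that they begin in degree $0$.

\subsection{Intermediate Extensions}
The next proposition is a form of Lysenko's description of the theta sheaves \cite{Ly}. The proof uses a recursion on weights, as in \cite{Sa}.

\begin{proposition}\label{ic}
If $r_0\le k+1$, then $\theta_{r_0}$ is the trace function of a geometrically irreducible intersection complex on $P_{2k}^\vee$.
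\end{proposition}
\begin{proof}
Let $\cB$ be the smooth stack of pairs $(V,\eps)$, with $V$ an $\SL_2$-bundle and $\eps$ a basis of $\lambda(V)$. Let $\cB_r$ be the stratum where $V\cong\cO(r)\oplus\cO(-r)$. It has codimension $\max(0,2r-1)$, and it is the quotient of $\mathbb G_m$ by a connected group acting through the character $\mu^{2r}$. Consider sheaves on $\cB_r$ that transform by $\bar\chi$ under scaling of $\eps$. They vanish unless $n\mid2r$, and in that case they are geometrically multiples of $\cL_\chi(\eps(v_1)/\eps)$. So the intermediate extension of this sheaf from $\cB_{r_0}$ has trace function $t_r\,\chi(\eps(v_1)/\eps)$ on $\cB_r$. Here $t_r$ is the trace on a virtual Frobenius module, with $t_{r_0}=1$ and $t_r=0$ for $r<r_0$.

The map $x\mapsto V_x$ is smooth, because $\mathrm{ad}(V_x)/\cO(-2k-2)$ is an extension of $\cO(2k+2)$ by $\cO$ and so has no $H^1$. Its fibres are connected. Pulling back by $x\mapsto(V_x,\eps(v_0))$ therefore gives an irreducible intersection complex $K$. It is pure of weight $0$ and monodromic for scaling of $x$.

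We show by induction on $r>r_0$ that $K$ has trace $\theta_{r_0}$ on the stratum $r$. As $t_r$ does not depend on $k$, we may take $k=r-1$, so that this stratum is the point $0$. The support of $K$ has dimension $\delta=2r-1$ if $r_0=0$, and $\delta=2(r-r_0)$ if $r_0=n/2$. The stalk of $K$ at $0$ has weights less than $\delta$, and the costalk has weights greater than $\delta$ \cite{BBD}. By the contraction principle for monodromic complexes (see \cite{Br}), the costalk is $R\Gamma_c(P_{2k}^\vee,K)$. The induction hypothesis now gives
\begin{equation}\label{weights}
t_r-\theta_{r_0}(0)=\tr(\mathrm{Frob},\text{costalk})-\sum_x\theta_{r_0}(x).
\end{equation}
If $r\not\equiv r_0\pmod n$, then $\theta_{r_0}(0)$ and $\sum_x\theta_{r_0}(x)$ both vanish, by (\ref{ft}) and (\ref{easy}). Otherwise $\theta_{r_0}(0)$ has weight at most $2(r-r_0)-2<\delta$, while
\[
\sum_x\theta_{r_0}(x)=q^{r-1-r_0+(r+r_0)/n}
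\]
has weight greater than $\delta$. The two sides of (\ref{weights}) have no weight in common, so both are zero.
\end{proof}

\subsection{Fourier Transforms}
Define two functions on $P_{2k}$, the second for $k+1\ge n/2$:
\[
f_k^0(m)=\tau(m,k+1)/G_1,\qquad f_k^1(m)=\tau(m,k+1-n/2).
\]
The Fourier transform preserves irreducible perverse sheaves \cite[\S1]{Lau}. By propositions \ref{fourier} and \ref{ic}, each of these functions is, up to a fixed sign, the trace function of a geometrically irreducible perverse sheaf. Both functions are invariant under $\SL_2$, because $\theta_{r_0}$ is, and both transform by a power of $\chi$ under scaling. If $m$ is monic of degree $2k-e$ with $e\le n-2$, then (\ref{hecke}) gives
\begin{equation}\label{f0}
f_k^0(m)=\frac{G_{e+1}}{G_1}\,\tau(m,k-e).
\end{equation}

\section{Monodromy}\label{sec:monodromy}
Let $U_d$ be the space of monic squarefree polynomials of degree $d$. Let $B_d$ be the braid group, with generators $\sigma_i$ and exponent sum $w$. The $S_d$-cover of $U_d$ is the complement of a relative normal crossings divisor in a smooth proper $\Z$-scheme. Hence a lisse sheaf on $U_d$ over $W(\bar{\mathbb F}_q)$ is tame, and has the same geometric monodromy group in both fibres \cite[XIII]{SGA1}.

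We embed $W(\bar{\mathbb F}_q)$ in $\C$ so that $\cL_\eta(f)$ corresponds to the branches of $f^{1/2n}$. Put $\zeta=e^{\pi i/n}$. Then $B_d$ acts on $\cL_\eta(\Delta)$ by $\zeta^w$.

\subsection{The Knizhnik--Zamolodchikov Equation}
Let $B_d$ act on $(\C^2)^{\otimes d}$ by the $R$-matrix of $U_\zeta(\mathfrak{sl}_2)$, normalized so that $(\sigma_i-1)(\sigma_i+\zeta^{-2})=0$. Let $W_i$ be the character of the weight space of weight $d-2i$. Then $W_i=W_{d-i}$ and $W_i(1)=\binom di$. Define
\[
X_j=\sum_{i\equiv j\ (n)}(W_i-W_{i-1}).
\]
The homological origin of such representations goes back to Lawrence \cite{Law}.

\begin{proposition}\label{kz}
On $U_d$, the function $\tau(\cdot,j)$ is the trace function of a virtual lisse sheaf whose character on $B_d$ is $X_j$.
\end{proposition}
\begin{proof}
It suffices to show that $C(\cdot,j)$ comes from a virtual lisse sheaf with character $W_j-W_{j-1}$. For squarefree $m$, the sum $\gs(m,c)$ vanishes unless $c=c_0m_1^2$, where $m=m_0m_1$ and $c_0$ is squarefree and prime to $m$. Put $j_0=\deg c_0$ and $d_1=\deg m_1$. Write $R$ for the resultant and $\chi_2$ for the quadratic character. Twisted multiplicativity and the formulas of Hasse--Davenport and Pellet (see \cite[\S2]{P3}) give
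\begin{multline*}
\gs(m,c_0m_1^2)=G_1^{j_0}(qG_2)^{d_1}\,\chi_2(\disc c_0\,\disc m_1)\\
\times\chi\left(\frac{\disc(c_0)\,R(c_0,m_1)^3\,\disc(m_1)^2}{R(c_0,m_0)\,R(m_1,m_0)^2}\right).
\end{multline*}
Let $\varpi$ be the projection from the space of triples $(m_0,m_1,c_0)$ to $U_d$, and let $\cL$ be the Kummer sheaf defined by the two characters above. The sheaves $R^i\varpi_!\cL$ are lisse over $W(\bar{\mathbb F}_q)$ and commute with base change. Indeed, after ordering all roots, $\varpi$ has a relative normal crossings compactification by moduli of stable pointed rational curves. Thus $C(\cdot,j)$ comes from a virtual lisse sheaf whose geometric class is
\begin{equation}\label{class}
\sum_{j_0+2d_1=j}(-1)^{j_0+d_1}[R\varpi_!\cL].
\end{equation}

Over $\C$, let $z_a$ be the roots of $m$ and $t_i$ those of $c_0$. Give $z_a$ the weight $\lambda_a=1$ if it is a root of $m_0$, and $\lambda_a=-3$ otherwise. The factor involving $\chi$ then corresponds to $\disc(m)^{-1/4n}\Phi$, where $\kappa=n$ and
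\[
\Phi=\prod_{a<b}(z_a-z_b)^{\lambda_a\lambda_b/2\kappa}\prod_{i,a}(t_i-z_a)^{-\lambda_a/\kappa}\prod_{i<i'}(t_i-t_{i'})^{2/\kappa}.
\]
We use the following theorem of Schechtman and Varchenko \cite{SV}; see also \cite{Ko2}. For generic $\lambda_a$ and $\kappa$, the fibrewise compactly supported cohomology of the local system of branches of $\Phi$ lies in degree $j_0$. Its part antisymmetric in the $t_i$ is the solution sheaf of the KZ equation on singular vectors of depth $j_0$ in the tensor product of the Verma modules $M_{\lambda_a}$. The identification is compatible with permutations of the pairs $(z_a,\lambda_a)$.

The class of these singular vectors is that of the weight space of depth $j_0$ minus that of depth $j_0-1$. In this form the equality of virtual characters holds for all parameters, since both sides are holomorphic in $\lambda_a$ and $1/\kappa$.

Now take the $d$th tensor power of the resolution
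\[
0\to M_{-3}\to M_1\to\C^2\to0.
\]
Its differentials commute with the KZ operators. The summand indexed by $m_1$ lies in degree $-d_1$, has its depth shifted by $2d_1$, and carries the Koszul sign, which is $\chi_2(\disc m_1)$. So (\ref{class}) is the difference of the KZ local systems on the weight spaces of depths $j$ and $j-1$ in $(\C^2)^{\otimes d}$, twisted by $\disc(m)^{-1/4n}$. The twisted connection has residue $(P-1)/n$ along $z_a=z_b$, where $P$ is the transposition. By Kohno's theorem \cite{Ko1}, and continuity in $\kappa$, its characters are the $W_i$.
\end{proof}

By the reflection principle, $X_j(1)$ counts the walks of $d$ steps $\pm1$ from $0$ to $d-2j$ inside $[0,n-2]$, provided that $d-2j$ lies in this interval. This number is positive for $j\ge0$.

\begin{corollary}\label{lisse}
The functions $f_k^0$ and $f_k^1$ are the trace functions of intersection complexes $\cF_k^0$ and $\cF_k^1$ with support $P_{2k}$, which are lisse sheaves on the set of squarefree binary forms. If $j\ge0$ and $d-2j\in\{0,1,n-3,n-2\}$, then $\tau(\cdot,j)$ is the trace function of a lisse sheaf $\cV_{d,j}$ on $U_d$, with character $X_j$.
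\end{corollary}
\begin{proof}
The perverse sheaves of section \ref{sec:sheaves} have nonzero generic rank, so they are intermediate extensions from an open set. Positivity of $X_j(1)$ fixes the sign. By proposition \ref{kz}, the generic local system is a constituent of a sheaf lisse on $U_{2k}$. The lisse locus is stable under $\SL_2\times\mathbb G_m$, so it contains all squarefree forms. Now restrict to $U_{2k}$ and $U_{2k-1}$, and use (\ref{f0}).
\end{proof}

\subsection{Spin and Weil Representations}
Let $d=2g+1\ge3$. Let $H$ be the local system on $U_d$ given by $H^1$ of the complete curve $y^2=m(t)$. We take coefficients in $\Z/8$ if $n=4$, and in $\Z/3$ if $n=6$. The braid group acts through the reduced Burau representation at $-1$, with each $\sigma_i$ a transvection. Let $\Gamma\subset\Sp(H)$ be the image.

For $n=4$, let $\gamma_1,\dots,\gamma_d$ be Clifford generators with $\gamma_i^2=1$. Let $S$ be the simple module, of dimension $2^g$, of the even Clifford algebra. The braid group acts on it by
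\[
\sigma_i\mapsto(1+\gamma_i\gamma_{i+1})/\sqrt2.
\]
For $n=6$, we have $\Gamma=\Sp(H)$ \cite{AC}. Let $\omega$ be the Weil representation of $\Gamma$, of dimension $3^g$, in which $\sigma_i$ has eigenvalues $1$ and $\zeta^{-4}$. It is the sum of two irreducible representations. The next lemma is essentially due to Jones and Goldschmidt \cite{Jo,GJ}.

\begin{lemma}\label{markov}
If $n=4$, then $X_g=\zeta^w\tr S$. If $n=6$, then $X_g+X_{g-1}=\zeta^{4w}\tr\omega$.
\end{lemma}
\begin{proof}
Put $\delta=\zeta+\zeta^{-1}=\sqrt{n/2}$. The normalized quantum trace $T=\delta^{-d}\sum_i\zeta^{d-2i}W_i$ is the unique trace on the Hecke algebra with $T(1)=1$ and $T(\beta\sigma_i)=(\zeta/\delta)T(\beta)$ for $\beta\in B_i$; see \cite{Jo}. Summation by parts and the symmetry $X_{d+1-j}=-X_j$ give
\[
\delta^dT=\sum_{0\le d-2j\le n-2}\frac{\sin((d-2j+1)\pi/n)}{\sin(\pi/n)}\,X_j.
\]
So $\delta^{2g}T$ equals $X_g$ when $n=4$, and $X_g+X_{g-1}$ when $n=6$.

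The operators $\zeta S(\sigma_i)$ and $\zeta^4\omega(\sigma_i)$ satisfy the Hecke relation. Each is a polynomial in a single operator $u_i$. In the first case $u_i=\gamma_i\gamma_{i+1}$. In the second it is the Heisenberg operator attached to the $i$th vanishing cycle. The constant terms of these polynomials are $\zeta/\sqrt2$ and $(2+\zeta^4)/3=\zeta/\sqrt3$. The $u_i$ commute up to scalars, and every non-scalar monomial in them has trace zero. Hence the normalized traces satisfy the conditions that characterize $T$.
\end{proof}

\begin{lemma}\label{arf}
Let $n=4$. The representation $S$ factors through $\Gamma$. If $\beta\in\Gamma$ permutes the $d$ roots cyclically, then $\det(1-\beta)$ is odd and
\[
\tr S(\beta)=\leg2{\det(1-\beta)}.
\]
\end{lemma}
\begin{proof}
Let $\beta$ be a braid whose closure $K$ is a knot. Then $\tr S(\beta)=\delta^{2g}\zeta^{-w}T(\beta)$ is the Jones polynomial of $K$ at $i$ \cite{Jo}. This equals $(-1)^{\mathrm{Arf}(K)}$ \cite{Mu}. By Levine's theorem \cite{Le}, the Arf invariant vanishes exactly when the Alexander polynomial of $K$ at $-1$ is $\pm1$ modulo $8$. Since $d$ is odd, Burau's formula identifies that value with $\pm\det(1-\beta)$. This proves the formula for braids.

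Suppose that $\beta_0$ acts trivially on $H$. It is then a pure braid, and $\tr S(\beta_0\beta)=\tr S(\beta)$ for all $\beta$ as above. These $S(\beta)$ span $\mathrm{End}(S)$, because the elements $S(\sigma_i^2)=\gamma_i\gamma_{i+1}$ generate it. Therefore $S(\beta_0)=1$.
\end{proof}

Put $\xi=\eta$ if $n=4$, and $\xi=\chi^2$ if $n=6$. The two lemmas and corollary \ref{lisse} give isomorphisms of geometric local systems
\begin{equation}\label{geom}
\begin{aligned}
\cV_{2g+1,g}&\cong S\otimes\cL_\xi(\Delta)&&(n=4),\\
\cV_{2g+1,g}\oplus\cV_{2g+1,g-1}&\cong\omega\otimes\cL_\xi(\Delta)&&(n=6).
\end{aligned}
\end{equation}
Each sheaf $\cV_{2g+1,j}$ occurring here is geometrically irreducible. For $n=6$ this holds because both are nonzero and $\omega$ has two constituents.

\section{Specialization}\label{sec:special}
To make (\ref{geom}) arithmetic, we send roots to infinity and follow one Frobenius element through all degrees.

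\subsection{Specialization Functors}
The sheaves $H$, $\cL_\xi(\Delta)$ and $\cV_{2g+1,j}$ have finite geometric monodromy, and geometrically they lift to characteristic zero. By Abhyankar's lemma their inertia is tame in the families below. Choose $M$ prime to $p$ and divisible enough to kill it, with $2n\mid M$.

For $b\in\Fq^\times$, pull a sheaf back from $U_d$ along the family $m(t)(t+bs^{-M})$, where $m\in U_{d-1}$ and $s$ is a formal parameter. The result extends across $s=0$. Its restriction there is a lisse sheaf on $U_{d-1}$, and we denote this operation by $\Psi_b$. In the same way, the two-parameter family
\begin{equation}\label{family}
m(t)(t+\beta_1)(t+\beta_2),\qquad\beta_1=4s_1^{-M},\quad\beta_2=\tfrac14(s_1s_2)^{-M},
\end{equation}
defines a functor $\Psi$ from sheaves on $U_{2g+1}$ to sheaves on $U_{2g-1}$. It may be computed by letting $s_1$ and $s_2$ tend to $0$ in either order. In particular, $\Psi=\Psi_4\Psi_{1/4}$.

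\begin{lemma}\label{model}
We have $\Psi\cL_\xi(\Delta)=\cL_\xi(\Delta)$, and $\Psi H$ is the sum of $H$ and a trivial local system of rank two.
\end{lemma}
\begin{proof}
The invariant $\Delta$ of (\ref{family}) is $\Delta(m)\cdot16\beta_2^2(\beta_1\beta_2)^{4g-2}$ times a principal unit. Both $16\beta_2^2$ and $\beta_1\beta_2$ are $M$th powers, which proves the first claim.

For the second, let $s_1\to0$ first. The curve acquires reduction of compact type. Its components are $y^2=m(t)$ and the elliptic curve $y^2=t(t+\lambda)(t+1)$, with $\lambda=16s_2^M$. The latter is a split Tate curve over $\Fq((s_2))$, with parameter
\[
\frac{\lambda^2}{256}(1+\cdots)=s_2^{2M}(1+\cdots).
\]
This is an eighth power if $n=4$ and a cube if $n=6$. So the relevant torsion is rational.
\end{proof}

Write $\cV'\subset\cV$ if every constituent of $\cV'$ occurs in $\cV$ with at least the same multiplicity.

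\begin{proposition}\label{branch}
Let $k,g\ge1$.
\begin{enumerate}
\item If $n=4$ and $b$ is a fourth power, then
\begin{gather*}
[\Psi_b\cV_{2k+1,k}]=[\cV_{2k,k}]+[\alpha\cV_{2k,k-1}],\\
\alpha\cV_{2k-1,k-1}\subset\Psi_b\cV_{2k,k}.
\end{gather*}
\item If $n=6$, then $\cV_{2g-1,g-1}\subset\Psi\cV_{2g+1,g-1}$ and $\alpha\cV_{1,0}\subset\Psi\cV_{3,1}$. For $g\ge2$, we have $\alpha^2\cV_{2g-1,g-2}\subset\Psi\cV_{2g+1,g}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\cF$ be $\cF_k^0$ or $\cF_k^1$, and let $1\le e\le3$. Suppose that the trace function of $\cF$ on $U_{2k-e}$ is that of a lisse sheaf $\cV'$. The saturation of $U_{2k-e}$ under $\SL_2\times\mathbb G_m$ has codimension $e-1\le2$. By the support condition, only $\cH^0\cF$ and $\cH^1\cF$ can be nonzero on a dense invariant open subset of it. So generically on $U_{2k-e}$ we have $[\cV']=[\cH^0]-[\cH^1]$, and hence $\cV'\subset\cH^0$.

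The sheaf $\cH^0$ is the underived direct image of a lisse sheaf, so its stalks embed in the inertia invariants of nearby stalks. Therefore $\cV'$ occurs in the specialization of $\cF$ along a family $m(t)\prod(1+t/\beta_i)$ of squarefree forms with $\beta_i\to\infty$. Passing to the monic family twists $\cF$ by a power of $\chi(\prod\beta_i)$, according to (\ref{easy}). We apply this principle with (\ref{f0}).

(1) The twist is trivial, since $b$ is a fourth power. On $U_{2k+1}$ and $U_{2k}$, the function $f_{k+1}^1$ is $\tau(\cdot,k)$. This gives $\cV_{2k,k}\subset\Psi_b\cV_{2k+1,k}$. The function $f_{k+1}^0$ is $(G_2/G_1)\tau(\cdot,k)$ on $U_{2k+1}$ and $(G_3/G_1)\tau(\cdot,k-1)$ on $U_{2k}$. Since $G_1G_3=q=G_2^2$, we have $G_3/G_2=\alpha$. This gives $\alpha\cV_{2k,k-1}\subset\Psi_b\cV_{2k+1,k}$.

Along the family $m(t)(1+st)$, the sheaves $\cF_{k+1}^0$ and $\cF_{k+1}^1$ differ geometrically by $\cL_{\chi^2}(s)$. So the two pieces lie in different eigenspaces of inertia. Each has rank $2^{k-1}$, and together they exhaust $\Psi_b\cV_{2k+1,k}$. The last inclusion follows from $f_k^0$ on $U_{2k}$ and $U_{2k-1}$.

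(2) For the family (\ref{family}) the twist is trivial, because $\beta_1\beta_2$ is an $M$th power. The function $f_{g+1}^1$ is $\tau(\cdot,g-1)$ on both $U_{2g+1}$ and $U_{2g-1}$, which gives the first inclusion. The function $f_{g+1}^0$ on the same spaces gives the third, since $G_4/G_2=G_3^2/G_2^2=\alpha^2$.

Finally, $f_2^0$ is $(G_2/G_1)\tau(\cdot,1)$ on $U_3$. It is the constant $G_3/G_1$ on $U_2$, by (\ref{easy}). The twist is $\chi^3(4)=1$, so $\Psi_{1/4}\cV_{3,1}$ contains the constant sheaf twisted by $\alpha$. Now apply $\Psi_4$.
\end{proof}

\subsection{The Trace Formula}
\begin{theorem}\label{trace}
Let $g\ge1$, and let $F\in\pi_1(U_{2g+1})$ map to the Frobenius of $\Fq$. Then $F$ acts on $H$ by an element $\bar F$ of $\Gamma$. Write $\xi_F$ for its eigenvalue on $\cL_\xi(\Delta)$. If $n=4$, then
\[
\tr(F,\cV_{2g+1,g})=\alpha^g\,\xi_F\tr S(\bar F).
\]
If $n=6$, then
\[
\tr(F,\cV_{2g+1,g})+\alpha\tr(F,\cV_{2g+1,g-1})=\alpha^g\,\xi_F\tr\omega(\bar F).
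\]
\end{theorem}
\begin{proof}
Let $F_0$ be the Frobenius at the point $m=t$ of $U_1$. Given $F_{g-1}$, lift it to the fundamental group of the base of the family (\ref{family}), and let $F_g$ be its image in $\pi_1(U_{2g+1})$. Then $F_g$ maps to the Frobenius of $\Fq$, and it acts on a sheaf $\cV$ as $F_{g-1}$ acts on $\Psi\cV$.

By lemma \ref{model} and induction, $F_g$ acts trivially on $H$ and $\cL_\xi(\Delta)$. So does its commutator with any element of the geometric fundamental group. By (\ref{geom}), these commutators act trivially on $\cV_{2g+1,j}$. Schur's lemma shows that $F_g$ acts on $\cV_{2g+1,j}$ by a scalar.

We claim that the scalar is $\alpha^j$. This holds for $\cV_{1,0}$, by (\ref{easy}). If $n=4$, then $4$ is a fourth power, and proposition \ref{branch}(1) gives $\alpha\cV_{2g-1,g-1}\subset\Psi\cV_{2g+1,g}$. If $n=6$, the three inclusions of proposition \ref{branch}(2) cover all cases. The claim follows by induction.

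Finally, write $F=\beta F_g$ with $\beta$ geometric, and apply (\ref{geom}) to $\beta$.
\end{proof}

\section{The Class Number Formula}\label{sec:formula}
\subsection{Odd Degree}\label{sec:odd}
\begin{proof}[Proof of theorem \ref{quartic}(1) and theorem \ref{sextic}]
In degree one use (\ref{easy}). Otherwise apply theorem \ref{trace} to the Frobenius $F$ at $m$, so that $\xi_F=\xi(\Delta)$. The class group of $\Fq[t,\sqrt m]$ is the group of rational points of the Jacobian. Hence $h\equiv\det(1-\bar F)$ modulo $8$ or $3$, respectively.

If $n=4$ and $m$ is irreducible, then $\bar F$ permutes the roots cyclically, and lemma \ref{arf} gives $\tr S(\bar F)=(2/h)$.

If $n=6$, we use the character formula for the Weil representation \cite{Th}. It states that $|\tr\omega(\bar F)|^2=\#\ker(\bar F-1)$, and that
\[
\tr\omega(\bar F)=\leg{(-1)^g\det(\bar F-1)}3
\]
when the kernel is zero. The kernel has the same order as the rational $3$-torsion of the Jacobian.
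\end{proof}

\subsection{Even Degree}\label{sec:even}
Let $n=4$, and let $m$ be monic and squarefree of degree $2k$. Let $F$ be the Frobenius of $\Fq((s))$ that fixes a compatible system of roots of $s$. It acts on the curve $\tilde Y:y^2=m(t)(1+s^Mt)$, of genus $k$. Note that $16$ is an eighth power in $\Fq$. Theorem \ref{trace} and proposition \ref{branch}(1) therefore give
\begin{equation}\label{eventrace}
\tau(m,k)+\alpha\,\tau(m,k-1)=\alpha^k\,\eta(\disc m)\tr S(\bar F).
\end{equation}
Since $\eta(\disc m)=\eta(\Delta)\eta(4)$ and $\eta(4)=\pm1$, the next lemma completes the proof of theorem \ref{quartic}.

\begin{lemma}
If $m=\pi$ is irreducible, then $\tr S(\bar F)=\leg2h\big(\eta(4/b)+\bar\eta(4/b)\big)$.
\end{lemma}
\begin{proof}
The special fibre of $\tilde Y$ is the curve $Y:y^2=\pi(t)$ with its two points $\infty_\pm$ glued. Put $x=1/t$. Near the node, $\tilde Y$ has an equation $y'^2=x(x+s^M)$, that is,
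\[
(2x+s^M+2y')(2x+s^M-2y')=s^{2M}.
\]
The two factors restrict to the local parameter $4/t$ on the two branches.

Let $J$ be the Jacobian of $Y$, and $J'$ the generalized Jacobian for $\infty_++\infty_-$. Let $T$ be the $2$-adic Tate module of the Jacobian of $\tilde Y$. We use the uniformization of degenerating Jacobians (\cite[IX]{SGA7}, \cite[III.8]{FC}). As a module over $F$, it identifies $T$ with the Tate module of the $1$-motive $\Z\to J'$, $1\mapsto Q$. Here $Q$ is the class of $\cO(\infty_+-\infty_-)$, trivialized at $\infty_\pm$ by the above parameters. We identify $H$ with $T/8T$. This may replace $\bar F$ by its inverse, which is harmless because $\tr S$ is real.

Split the weight filtration as $T=\Z_2v'\oplus T_0\oplus\Z_2v''$. Here $T_2J'=\Z_2v'\oplus T_0$, the vector $v'$ is a generator of $\Z_2(1)$ lifting $\zeta$, and $v''$ lifts $1\in\Z$. Define
\[
D=\det\big(F-1:T_0\oplus\Z_2v''\to\Z_2v'\oplus T_0\big).
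\]
The proof has two steps.

First we compute $D$. The fundamental unit has divisor $\pm R(\infty_+-\infty_-)$, where $R=\deg u_1$, and $\#J(\Fq)=hR$. Its expansions at the two points begin with $2t^R$ and $(b/2)t^{-R}$. Hence $RQ$ lies in $\mathbb G_m(\Fq)\subset J'$. Modulo eighth powers it equals $(4/b)^{\pm1}$, since the factor $4$ in the parameters contributes a power of $16$.

Write $(4/b)^{(q-1)/8}=\zeta^a$, so that $\eta(4/b)=\zeta^{\pm a}$. The vector $(F-1)v''$ represents the Kummer class of $Q$ in $T_2J'/(F-1)T_2J'$. As $(F-1)v'=(q-1)v'$, we get
\[
R(F-1)v''\in a'v'+(F-1)T_0,\qquad a'\equiv\pm a\pmod 8.
\]
It follows that $RD=\pm a'\det(F-1\mid T_2J)=\pm a'hR$. Therefore $D\equiv\pm ah\pmod8$.

Next we compute the trace. The element $\bar F$ fixes one root and permutes the other $2k$ cyclically. Let $\sigma$ be a conjugate of $\sigma_1$ that exchanges the fixed root with another. It acts on $H$ as a transvection along some vector $v$. Both $\bar F\sigma$ and $\bar F\sigma^{-1}$ permute all the roots cyclically, and $S(\sigma)+S(\sigma^{-1})=\sqrt2$. By lemma \ref{arf},
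\[
\sqrt2\tr S(\bar F)=\leg2{\det(1-\bar F\sigma)}+\leg2{\det(1-\bar F\sigma^{-1})}.
\]
Modulo $8$, the operator $1-\bar F$ kills $v'$ and has image in $\Z_2v'\oplus T_0$. So its determinant is $0$, and its adjugate is $\pm D\langle\cdot,v'\rangle v'$. The formula for the determinant of a rank one perturbation gives
\[
\det(1-\bar F\sigma^{\pm1})\equiv\pm D\,\langle v,v'\rangle^2\pmod 8.
\]
These determinants are odd by lemma \ref{arf}. So $a$, $h$ and $\langle v,v'\rangle$ are odd, and both determinants are $\pm ah$ modulo $8$. We conclude that
\[
\tr S(\bar F)=\sqrt2\leg2{ah}=\leg2h(\zeta^a+\zeta^{-a}).\qedhere
\]
\end{proof}

\subsection{Consequences and Examples}
The sign cannot be expressed by residue symbols of the differences of the roots.

\begin{corollary}
Let $n=4$. Fix $p$, an odd $d\ge3$, and $N$ prime to $p$. Let $Z\to U_d$ be the cover obtained by adjoining the roots $z_a$ and the $N$th roots of all $z_a-z_b$. Among irreducible $\pi$ with a given Frobenius class in $Z$, the two values of $\tau(\pi,g)/\alpha^g\eta(\Delta)$ are equidistributed as $q\to\infty$.
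\end{corollary}
\begin{proof}
The commutator $[\sigma_1^2,\sigma_2^2]$ acts trivially on $Z$, and by $-1$ on $S$. Apply theorem \ref{trace} and the Chebotarev density theorem.
\end{proof}

In the following examples we use the formula $\tau(m,1)=q^{-1}G_1\sum_{x\in\Fq}\bar\chi(m(x))$, valid for $\deg m<n$ \cite[\S4]{P3}. Let $\mathcal J$ be the Jacobi sum $\sum_x\bar\chi(x)\chi_2(1-x)$.

\begin{example}
Let $n=4$ and $\pi=t^2-b$, with $b$ a nonsquare. Then $h=1$, $\Delta=16b$, and the fundamental unit $t+\sqrt\pi$ has norm $b$. Direct calculation gives $\tau(\pi,0)=1$ and $\tau(\pi,1)=\alpha\chi(b)$. Both sides of theorem \ref{quartic}(2) equal $\alpha(1+\chi(b))$.
\end{example}

\begin{example}
For $n=4$ and an irreducible cubic $\pi$, theorem \ref{quartic} reads
\[
\sum_x\bar\chi(\pi(x))=\mathcal J\,\eta(\Delta)\leg2h.
\]
Take $q=17$ and $\eta(3)=e^{\pi i/4}$, so that $\mathcal J=-1-4i$. For $\pi=t^3+t+3$ we have $h=17$ and $\eta(\Delta)=i$, and the sum is $4-i$. For $\pi=t^3+9t+13$ we have $h=19$ and $\eta(\Delta)=1$, and the sum is $1+4i$.
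\end{example}

\begin{example}
For $n=6$ and a squarefree cubic $m$ with $3\nmid h$, theorem \ref{sextic} reads
\[
\sum_x\bar\chi(m(x))=-\mathcal J\left(1+\chi^2(\Delta)\leg h3\right).
\]
Take $q=13$ and $\chi(2)=e^{\pi i/3}$, so that $\mathcal J=-1-2\sqrt{-3}$. The polynomials $t^3+2$ and $t^3+t$ both have $\Delta=1$. Their class numbers are $19$ and $20$, and the sums are $2+4\sqrt{-3}$ and $0$.
\end{example}

\end{document}
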